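\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{problem}[thm]{Problem}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}
\newcommand{\bS}{\mathbb S}\newcommand{\bK}{\mathbb K}
\newcommand{\bO}{\mathbb O}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bH}{\mathbf H}\newcommand{\one}{\mathbf 1}
\newcommand{\dG}{\check G}\newcommand{\dg}{\check{\mathfrak g}}
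\newcommand{\ff}{\mathfrak f}\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}\newcommand{\fp}{\mathfrak p}
\newcommand{\gr}{\mathrm{gr}}\newcommand{\aff}{\mathrm{aff}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\QCoh}{QCoh}\DeclareMathOperator{\tr}{tr}

\title[Simple birepresentations of affine Soergel bimodules]
{On simple birepresentations of affine Soergel bimodules via Arthur parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a split reductive group. We describe the simple graded
birepresentations of its affine Soergel category, in characteristic zero, in
terms of the Langlands dual group $\dG$. They correspond bijectively to pairs
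consisting of a homomorphism $\SL_2\times\SL_2\to\dG$ and a simple module
category, of a specified kind, over the representations of an explicit algebraic
group. Their annihilators correspond bijectively to the conjugacy classes of
such homomorphisms. This gives the affine counterpart, in all types and for all
cells, of the reduction theorem of
Mackaay--Mazorchuk--Miemietz--Tubbenhauer--Zhang for finite Coxeter groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Mazorchuk--Miemietz \cite{MM} introduced simple birepresentations as a
categorical analogue of simple modules. For the Soergel bimodules of a finite
Coxeter group, Mackaay--Mazorchuk--Miemietz--Tubbenhauer--Zhang \cite{MMMTZ2}
identified them with module categories over the fusion categories that Lusztig
attached to cells. We treat the same question for affine Weyl groups.

\subsection{The classification problem.}
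Let $G$ be a split connected reductive group with extended affine Weyl group
$W$, and let $k=\overline{\mathbb Q}_\ell\cong\mathbb C$. Let $\cS_\hbar$ be the
monoidal category of semisimple complexes on the affine flag variety that are
equivariant for the Iwahori subgroup and for loop rotation. Its indecomposable
objects are $B_w(n)$, for $w\in W$ and $n\in\mathbb Z$. If $G$ is almost simple
and simply connected, this is the Soergel category of the affine Weyl group in
the root span realization \cite{EW}, \cite[Part III]{RW}. Other groups give its
extended versions.

A \emph{birepresentation} is an additive, idempotent complete module category
$\cM$ such that, for any two objects, $\Hom(X,Y(n))=0$ for $n\ll0$. It is
\emph{simple} if it is nonzero and has no nonzero proper stable ideal of
morphisms. It is \emph{finitary} if the spaces $\bigoplus_n\Hom(X,Y(n))$ are
finite-dimensional and there are finitely many indecomposable objects up to
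shift. Its \emph{annihilator} is the ideal of morphisms that act by zero. We
call the annihilator of a simple birepresentation a \emph{primitive ideal}.

\begin{problem}\label{problem}
Classify the simple birepresentations of $\cS_\hbar$ and their annihilators.
\end{problem}

A simple birepresentation has an \emph{apex}, the lowest two-sided cell that
acts nontrivially. In finite type the apex determines the annihilator
\cite{MMMTZ1}, and the remaining datum is a module category over an asymptotic
category \cite{MMMTZ2}. In affine type $A$, Mackaay--Miemietz--Vaz \cite{MMV1}
constructed finitary simple birepresentations with subregular apex. In
\cite{MMV2} they developed a theory for infinite Coxeter groups, gave a
reduction process for the classification, and studied extended affine type $A$
in detail.

\subsection{Main result.}
Let $\Psi$ be the finite set of conjugacy classes of homomorphisms
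$\psi:\SL_2\times\SL_2\to\dG$. These are the Arthur parameters that are trivial
on the Weil group. Fix a representative of each class. Let $e,x\in\dg$ be the
nilpotent elements given by the first and second factor, and let $F$ be the
centralizer of the first factor, so that $x\in\ff=\operatorname{Lie}F$. Put
\[
 H_\psi=\{(g,t)\in F\times\Gm \mid \Ad_g x=t^2x\}.
\]
The grading shift on $\Rep(H_\psi)$ is the tensor product with the character
$t^{-1}$. We call a birepresentation $\cN$ of $\Rep(H_\psi)$ \emph{split} if,
for every $N\in\cN$, the functor $V\mapsto VN$ takes short exact sequences to
split exact sequences.

\begin{thm}\label{thm:main}
The equivalence classes of simple birepresentations of $\cS_\hbar$ are in
bijection with the pairs $(\psi,\cN)$, where $\psi\in\Psi$ and $\cN$ is an
equivalence class of simple split birepresentations of $\Rep(H_\psi)$. The
birepresentation $\cM(\psi,\cN)$ attached to a pair has the following
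properties.
\begin{enumerate}
\item (Apex.) Its apex is the cell that corresponds to $e$ under Lusztig's
bijection \cite{Lu89}.
\item (Finiteness.) It is finitary if and only if $\cN$ is. For every $\psi$
there is a finitary $\cN$.
\item (Annihilator.) Its annihilator $\cI_\psi$ depends only on $\psi$, and
$\psi\mapsto\cI_\psi$ is a bijection from $\Psi$ onto the set of primitive
ideals of $\cS_\hbar$. If $\psi$ and $\psi'$ agree on the first factor, then
$\cI_\psi\subseteq\cI_{\psi'}$ if and only if $x'\in\overline{\Ad_F x}$.
\end{enumerate}
\end{thm}

Here are some special cases.
\begin{itemize}
\item \emph{The case $x=0$.} Here $H_\psi=F\times\Gm$ and every
birepresentation is split. The category $\Rep(F)$ is the asymptotic category of
the canonical left cell \cite{Be04,BO}. So this part of the classification has
the same form as in finite type. It accounts for all simple birepresentations
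with the given apex exactly when $F^\circ$ is a torus.
\item \emph{The lowest cell.} Here $e=0$ and $F=\dG$. The primitive ideals with
this apex correspond to the nilpotent orbits of $\dG$.
\item \emph{Type $A$.} For $G=\SL_n$ or $\mathrm{GL}_n$, the number of primitive
ideals is the coefficient of $z^n$ in $\prod_{i,j\geq1}(1-z^{ij})^{-1}$.
\item \emph{Type $G_2$.} There are five two-sided cells and eleven primitive
ideals.
\end{itemize}

The classification of primitive ideals is fully explicit. For birepresentations
the theorem is a reduction to module categories, as is the main theorem of
\cite{MMMTZ2}. We do not enumerate the module categories over $\Rep(H_\psi)$.
Already for $x=0$ they include all fibre functors on $\Rep(F)$.

\subsection{A Satake equivalence for each cell}
Let $c$ be the cell of the orbit $\bO$ of $e$. Let $\cS^c$ be the quotient of
$\cS_\hbar$ by the loop rotation parameter $\hbar$ and by the cells whose orbits
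lie in $\overline\bO\setminus\bO$. Give $R=\Sym(\ff)$ the grading with $\ff$ in
degree two. Let $\cV$ be the monoidal category of $F$-equivariant graded
$R$-modules of the form $E\otimes R$, with $E\in\Rep(F\times\Gm)$.

\begin{thm}\label{thm:cell}
There is an additive bicategory $\bS$ with objects $1,2$ and endomorphism
categories $\bS_{11}\simeq\cS^c$ and $\bS_{22}=\cB$, with the following
properties.
\begin{enumerate}
\item Every $1$-morphism $2\to1$ has a left adjoint, and every $1$-morphism
$1\to2$ has a right adjoint.
\item There is a $1$-morphism $L:2\to1$, with left adjoint $L^*$, such that
$LL^*$ is a shift of $B_d$ for some $d\in c$ and the counit $L^*L\to\one_2$ is a
split epimorphism.
\item The category $\cB$ is rigid, and there is a full, essentially surjective
monoidal functor $\cB\to\cV$ with nilpotent kernel.
\end{enumerate}
All these data are compatible with the grading shifts.
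\end{thm}

For $e=0$, the category $\cV$ describes the semisimple complexes on the affine
Grassmannian, by Bezrukavnikov--Finkelberg \cite{BF}. Theorem~\ref{thm:cell}
supplies a substitute for this spherical category in every cell.

\subsection{Strategy of the proof of the main Theorem~\ref{thm:main}}
We recover a birepresentation of $\cS^c$ from a birepresentation of the smaller
category $\cB$. Adjunction computes all morphisms of the former inside the
latter. This is an additive form of the full faithfulness theorems of
Ben-Zvi--Gunningham--Orem \cite{BGO} and Campbell--Dhillon \cite{CD}.
Lin--Pham--Yu \cite{LPY} combine such an adjunction with a retraction to pass
from spherical to Iwahori level. In birepresentation theory the corresponding
step is $H$-cell reduction \cite{MMMTZ1,MMV2}. We prove the short version that
we need.

The main work is to compute $\cB$, including its morphisms of positive degree.
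By Bezrukavnikov's equivalence \cite{Be16}, Soergel bimodules are bimodules over
the noncommutative Springer resolution. We take the orbit $\bO$ as the second
object of $\bS$. Extensions on $\bO$ come from its normal bundle and from the
unipotent radical of the centralizer of $e$. A comparison of weights shows that,
up to a nilpotent ideal, only the normal directions in $\ff$ contribute to
$\cB$. A simple birepresentation of $\cV$ then localizes to a single nilpotent
orbit in $\ff$, and this orbit gives the second $\SL_2$.

\subsection{Organization.}
Section~\ref{sec:conv} contains two general lemmas on module categories.
Section~\ref{sec:coh} recalls Bezrukavnikov's theorem and deduces its graded
form. Theorem~\ref{thm:cell} is proved in Section~\ref{sec:cell}. We study the
birepresentations of $\cV$ in Section~\ref{sec:V} and prove
Theorem~\ref{thm:main} in Section~\ref{sec:proof}. Section~\ref{sec:case}
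computes a central character for the basic finitary example attached to $\psi$.

\subsection{Notations}
We take $G$ over $\mathbb F_q$, with $\ell\nmid q$, and fix $q^{1/2}\in k$. Write
$W=W_\aff\rtimes\Omega$, where $\Omega$ consists of the elements of length zero.
Let $\cD$ be the Iwahori-equivariant constructible derived category of the
affine flag variety over $\overline{\mathbb F}_q$. Let $\cS\subset\cD$ be the
full subcategory of finite sums of the objects $B_w(n)=\mathrm{IC}_w[n]$. It is
rigid monoidal. By equivariant formality, $\cS$ is the quotient of $\cS_\hbar$
by the central morphism $\hbar:\one\to\one(2)$.

The split Grothendieck ring of $\cS$ is the Hecke algebra $\bH$. We put
$v=[\one(1)]$ and $b_w=[B_w]$. The bar involution fixes each $b_w$ and inverts
$v$. The dual group $\dG$ is defined over $k$, and $\Rep$ denotes
finite-dimensional algebraic representations. Monoidal products, compositions of
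$1$-morphisms and actions are written by juxtaposition.

\section{Conventions}\label{sec:conv}

Categories and functors are $k$-linear and additive. A \emph{module} is an
essentially small, idempotent complete module category. Its \emph{ideals} are
the ideals of morphisms that are stable under the action. If $g:V\to V'$ is a
morphism of the acting category, $g_X:VX\to V'X$ denotes its action on $X$.

\subsection{Reconstruction from one component}
Let $\bS$ be a bicategory with objects $1,2$, and let $\bS_{ab}$ be the category
of $1$-morphisms from $b$ to $a$. An $\bS$-module $\cM$ has components
$\cM_1,\cM_2$. It is \emph{generated by} $\cM_i$ if every object is a summand of
some $PN$, with $P$ a $1$-morphism and $N\in\cM_i$.

\begin{lem}\label{lem:morita}
Let $\{i,j\}=\{1,2\}$. Suppose that all objects of $\bS_{ji}$ have left
adjoints, or that all have right adjoints.
\begin{enumerate}
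\item The assignment $\cM\mapsto\cM_i$ is a bijection from the equivalence
classes of $\bS$-modules generated by their $i$-th component to the equivalence
classes of $\bS_{ii}$-modules.
\item For such a module $\cM$, restriction is a bijection from the ideals of
$\cM$ to the ideals of $\cM_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Passing to opposite categories exchanges the two hypotheses. So we may assume
that each $P\in\bS_{ji}$ has a left adjoint $P^\vee$. In any module,
\begin{equation}\label{eq:adj}
 \Hom_{\cM_j}(X,PN)\cong\Hom_{\cM_i}(P^\vee X,N).
\end{equation}
Hence a module functor that is fully faithful on $\cM_i$ is fully faithful on
the submodule generated by $\cM_i$.

(1) For an $\bS_{ii}$-module $\cN$, put $\cN^+_a=\Fun_{\bS_{ii}}(\bS_{ia},\cN)$.
The rule $(T\phi)(Q)=\phi(QT)$ makes $\cN^+$ an $\bS$-module, and evaluation at
$\one_i$ identifies $\cN^+_i$ with $\cN$. Let $I(\cN)\subset\cN^+$ be the
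submodule generated by this component. For any $\bS$-module $\cM$, the module
functor
\[
 \cM\longrightarrow(\cM_i)^+,\qquad X\longmapsto(Q\mapsto QX),
\]
is an equivalence on the $i$-th component. If $\cM$ is generated by $\cM_i$, it
therefore identifies $\cM$ with $I(\cM_i)$. Thus $I$ is inverse to restriction.

(2) The bijection \eqref{eq:adj} and its inverse are given by applying a
$1$-morphism and composing with a unit or counit. Both preserve every ideal, so
an ideal is determined by its $i$-th component. Conversely, let $\cJ$ be an
ideal of $\cM_i$. The morphisms $f$ such that $Qf\in\cJ$ for all composable
$1$-morphisms $Q$ with target $i$ form an ideal of $\cM$. Its $i$-th component
is $\cJ$.
\end{proof}

\subsection{Nilpotent ideals}
An ideal $\cJ$ is \emph{nilpotent} if, for some $n$, every composite of $n$
morphisms in $\cJ$ is zero.

\begin{lem}\label{lem:nil}
Let $\cA$ be a rigid monoidal category. A nilpotent two-sided tensor ideal
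$\cJ\subset\cA$ acts by zero on every simple $\cA$-module.
\end{lem}

\begin{proof}
Otherwise the morphisms $g_X$, for $g\in\cJ$, generate the unit ideal of the
module. Let $N\ne0$ be an object. After taking direct sums we can write
$\mathrm{id}_N=\alpha\circ g_X\circ\beta$, with $g:V\to V'$ in $\cJ$ and
$\beta:N\to VX$. Let $\beta':V^\vee N\to X$ and $f:\one\to T:=V'V^\vee$ be the
mates of $\beta$ and $g$. Then $f\in\cJ$ and
$g_X\circ\beta=V'\beta'\circ f_N$. So $f_N$ is a split monomorphism, and so is
\[
 (f^{\otimes n})_N=T^{n-1}f_N\circ\cdots\circ Tf_N\circ f_N .
\]
But $f^{\otimes n}$ is a composite of $n$ morphisms in $\cJ$, and it vanishes
for large $n$. This contradicts $N\neq0$.
\end{proof}

\section{The Soergel category and coherent bimodules}\label{sec:coh}

\subsection{Bezrukavnikov's equivalence}
Let $\widetilde G=\dG\times\Gm$ act on $\dg$ by $(g,t)y=t^2\Ad_gy$, and let
$\check\cN$ be the nilpotent cone. Bezrukavnikov--Mirkovi\'c \cite{BM} construct
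an equivariant tilting bundle on the Springer resolution that has the structure
sheaf as a summand. Its endomorphism algebra $A$, the noncommutative Springer
resolution, is finite over $\cO(\check\cN)$ and has finite global dimension. It
carries an action of $\widetilde G$ and an invariant idempotent $\epsilon$ with
\[
 \epsilon A\epsilon=\cO(\check\cN).
\]
The bundle of \cite{BM} is equivariant for the simply connected cover of the
adjoint group. We tensor its nontrivial summands with representations of that
cover so that the centre acts trivially. This changes $A$ only by a Morita
equivalence.

Let $\cC$ be the derived category of $\dG$-equivariant dg modules over
$A\otimes^{\mathbf L}_{\cO(\dg)}A^{\mathrm{op}}$ with finitely generated total
cohomology. Let $\cC^\gr$ be its $\widetilde G$-equivariant version. Both are
monoidal under $\otimes^{\mathbf L}_A$. They are rigid, since every object is
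perfect as a module on either side. The tilting bundle identifies them with the
convolution categories of the derived Steinberg variety. The line bundles on the
diagonal give invertible objects $\cO_\Delta(\lambda)\in\cC^\gr$, multiplicative
in the weight $\lambda$ of $\dG$.

For graded objects $K,K'$ we write $\Ext^n(K,K')$ for the Ext group of the
underlying ungraded objects. It is a representation of $\Gm$. We normalize the
twist $\langle m\rangle$ so that $\Hom(K,K'[n]\langle m\rangle)$ is its part of
weight $m$, and we put
\[
 (n)=[n]\langle n\rangle .
\]

\begin{thm}[{\cite[Theorem 1, Proposition 53, Theorems 54 and 55]{Be16}}]
\label{thm:bez}
There is a monoidal triangulated equivalence $\Phi:\cD\to\cC$ with the following
properties.
\begin{enumerate}
\item It sends the Wakimoto sheaf $J_\lambda$ to $\cO_\Delta(\lambda)$.
\item It intertwines Frobenius with the action of $q^{1/2}\in\Gm$.
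\item Let $c$ be the cell of a nilpotent orbit $\bO$. There are an integer $a$
and a bijection $w\mapsto M_w$ from $c$ to the simple $\dG$-equivariant
$A|_\bO$-bimodules, such that $\Phi(B_w)$ is the perverse coherent minimal
extension of $M_w[-a]$. In particular, its support is $\overline\bO$.
\end{enumerate}
\end{thm}

The sign convention in (2) is the one for which $\Ext^2(\one,\one)$ has weight
two on both sides. In \cite{Be16}, statement (3) is formulated after part of the
equivariance on one side is forgotten. That operation preserves the simple
objects and corresponds to restriction of scalars, so it gives the form above.
We identify $\cD$ with $\cC$ from now on.

\subsection{Graded lifts}
We use the following facts, which hold whenever the ungraded endomorphism
algebras are finite-dimensional; see \cite{GG}. An indecomposable graded object
stays indecomposable when the grading is forgotten. Hence every ungraded summand
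of a graded object has a graded lift. Two graded lifts of an indecomposable
object differ by a unique twist.

For a closed invariant subset $Y\subset\check\cN$, let $\cS_Y\subset\cS$ and
$\cC_Y^\gr\subset\cC^\gr$ be the full subcategories of objects supported on $Y$.

\begin{prop}\label{prop:lift}
There is a fully faithful monoidal functor $\cS\to\cC^\gr$ that lifts $\Phi$,
commutes with $(1)$, and has the following properties.
\begin{enumerate}
\item $\Hom_{\cC^\gr}(X,X'[i])=0$ for $X,X'\in\cS$ and $i\ne0$.
\item $\cS_Y$ generates the triangulated category $\cC^\gr_Y$, for every $Y$.
\item $K_0(\cC^\gr)=\bH$, and for $E\in\Rep(\dG)$ the central element
$z_E=[E\otimes\one]$ is bar-invariant.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: each $B_w$ has a graded lift.} Let $e\in\bO$ and let $A_e$ be the
fibre of $A$ at $e$. Since $\bO$ is quasi-affine, every finite-dimensional
representation of $Z_{\dG}(e)$ is a quotient of some $E\in\Rep(\dG)$. So the
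fibre of $M_w$ is a quotient of the graded equivariant bimodule
$A_e\otimes E\otimes A_e$. The radical of this object is stable under $\Gm$, so
its largest semisimple quotient is graded. The summand $M_w$ of that quotient
therefore has a graded lift. Minimal extension \cite{ArB} is defined in the same
way for $\widetilde G$-equivariant objects and commutes with forgetting the
grading. This gives a lift $\tilde B_w$. We take $\tilde B_1=\one$.

\emph{Step 2: generation.} Let $0\ne K\in\cC^\gr_Y$. Choose a simple subobject
$B_w$ of its lowest perverse cohomology, say in degree $i$. By
Theorem~\ref{thm:bez}(3), the perverse t-structure is local on $\check\cN$, so
$B_w\in\cS_Y$. There is a nonzero homogeneous map
$\tilde B_w[-i]\langle m\rangle\to K$. The perverse cohomology of its cone has
smaller total length. By induction, the twists of these lifts generate
$\cC^\gr_Y$.

\emph{Step 3: the neutral component.} Let $y,w\in W_\aff$. By
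Theorem~\ref{thm:bez}(2), the lifts define Weil structures on $B_y$ and $B_w$,
for which Frobenius acts by $q^{m/2}$ on the part of weight $m$ of each Ext
group. A Weil structure on $B_w$ is unique up to a scalar. For the standard Weil
structures of weight zero, $\Ext^n(B_y,B_w)$ is pure of weight $n$
\cite[\S3.1]{BY}. So there are real numbers $r_w$, with $r_1=0$, such that
$\Ext^n(\tilde B_y,\tilde B_w)$ has the single weight $n+r_w-r_y$. The groups
$\Ext^*(\one,B_w)$ and $\Ext^*(B_w,\one)$ are nonzero, because the
Kazhdan--Lusztig polynomial $P_{1,w}$ is nonzero. Hence $r_w\in\mathbb Z$. After
twisting the lifts,
\begin{equation}\label{eq:pure}
 \Ext^n(\tilde B_y,\tilde B_w)\ \text{has weight }n .
\end{equation}

Call a sum of objects $\tilde B_w(n)$ \emph{pure}. Let $K$ be any graded lift of
a semisimple complex on the neutral component. It is a sum of objects
$\tilde B_w[n]\langle m\rangle$. By \eqref{eq:pure} and the nonvanishing just
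used, $K$ is pure if and only if $\Ext^i(\one,K)$ has weight $i$ for all $i$.
The same holds with $\Ext^i(K,\one)$. The first of the adjunction isomorphisms
\[
 \Ext^i(\tilde B_w^\vee,\one)\cong\Ext^i(\one,\tilde B_w),\qquad
 \Ext^i(\tilde B_y\tilde B_w,\one)\cong\Ext^i(\tilde B_y,\tilde B_w^\vee)
\]
shows that $\tilde B_w^\vee$ is pure. The second then shows that
$\tilde B_y\tilde B_w$ is pure. So the pure objects form a monoidal category. By
\eqref{eq:pure} it satisfies (1), and forgetting the grading identifies it with
the neutral component of $\cS$. With Step 2, this identifies the Grothendieck
ring of the neutral component of $\cC^\gr$ with the Hecke algebra $\bH_\aff$ of
$W_\aff$. Note that $[\one\langle1\rangle]=-v$.

\emph{Step 4: the other components and the centre.} For a simple reflection $s$,
the standard and costandard sheaves lift to the fibre of
$\tilde B_s\to\one(1)$ and the cone of $\one(-1)\to\tilde B_s$. Their classes
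$b_s-v$ and $b_s-v^{-1}$ are the standard generator of $\bH_\aff$ and its
inverse. Let $\omega\in\Omega$ be the class of a weight $\lambda$. The sheaf
$J_\lambda$ is the product of $B_\omega$ with such standard and costandard
sheaves. The corresponding product in $\bH$ is the Bernstein element
$\theta_\lambda$. Hence there is a unique graded lift $D_\lambda$ of $B_\omega$
such that
\[
 [\cO_\Delta(\lambda)]=[D_\lambda]\cdot(\omega^{-1}\theta_\lambda),
 \qquad \omega^{-1}\theta_\lambda\in\bH_\aff .
\]
Conjugation by $D_\lambda$ fixes $\one$, so it preserves purity by the criterion
of Step 3. It therefore acts on $\bH_\aff$ as conjugation by $\omega$. Since
$\cO_\Delta(\lambda)$ and $\theta_\lambda$ are multiplicative in $\lambda$, we
get $D_{\lambda+\mu}\cong D_\lambda D_\mu$.

On the root lattice we thus have $D_\lambda=\one\langle m(\lambda)\rangle$, with
$m$ additive. The class
\[
 [\dg\otimes\one]=\operatorname{rk}\dG+\sum_\alpha(-v)^{m(\alpha)}\theta_\alpha,
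\]
where $\alpha$ runs over the roots, is central. By Bernstein's description of
the centre \cite[\S8]{Lu83}, its coefficients are invariant under the finite
Weyl group. So $m(\alpha)=m(-\alpha)$, and $m=0$. Therefore $D_\lambda=D_\omega$
depends only on $\omega$.

Put $\tilde B_{\omega w}=D_\omega\tilde B_w$ for $w\in W_\aff$. There are no
extensions between different components, so the sums of the objects
$\tilde B_y(n)$, $y\in W$, form the required copy of $\cS$. Finally
$z_E=\sum_\lambda\dim(E_\lambda)\theta_\lambda$, which is bar-invariant by
\cite[\S8]{Lu83}.
\end{proof}

We now regard $\cS$ as a full subcategory of $\cC^\gr$ and drop the tildes.

\subsection{Cell quotients}
Fix a nilpotent orbit $\bO$ with cell $c$. Put
$\partial=\overline\bO\setminus\bO$ and $\cU=\dg\setminus\partial$, so that
$\bO$ is closed in $\cU$. By definition, $\cS^c$ is the quotient of $\cS$ by the
morphisms that factor through $\cS_\partial$. Let $\cC^\gr(\cU)$ be the analogue
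of $\cC^\gr$ over $\cU$.

\begin{lem}\label{lem:quot}
Restriction induces a fully faithful monoidal functor $\cS^c\to\cC^\gr(\cU)$.
\end{lem}

\begin{proof}
By the localization theorem for equivariant coherent complexes, the Verdier
quotient $\cC^\gr/\cC^\gr_\partial$ embeds fully faithfully in $\cC^\gr(\cU)$.
By Proposition~\ref{prop:lift}(1),(2) and \cite[Theorem 4.3.2]{Bo}, there is a
bounded weight structure on $\cC^\gr$ with heart $\cS$. It restricts to one on
$\cC^\gr_\partial$ with heart $\cS_\partial$. In this situation the additive
quotient of the hearts embeds fully faithfully in the Verdier quotient
\cite[Proposition 8.1.1]{Bo}.
\end{proof}

\section{Comparison of a cell with its reductive centralizer}\label{sec:cell}

Keep $\bO$, $c$ and $\cU$. Choose a homomorphism $\SL_2\to\dG$ with nilpotent
elements $e,f\in\bO$, cocharacter $h$ and centralizer $F$. Then
$Z_{\dG}(e)=F\ltimes U$, with $U$ unipotent. The stabilizer of $e$ in
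$\widetilde G$ is
\[
 \widetilde Z=(F\times\Gm)\ltimes U,
\]
where $\Gm$ is embedded by $t\mapsto(h(t)^{-1},t)$. Weights of
$\widetilde Z$-modules refer to this copy of $\Gm$. Let
$\fu=\operatorname{Lie}U$, and let $\fs=\dg/[\dg,e]$ be the normal space of
$\bO$ at $e$. The representation theory of $\SL_2$ gives:
\begin{equation}\label{eq:weights}
 \fu^*\text{ has weights}\ge1,\qquad
 \fs\text{ has weights}\ge2,\qquad
 \text{the part of $\fs$ of weight $2$ is }\ff .
\end{equation}

\subsection{A bicategory of kernels}
Consider the sheaves of algebras $A_1=A|_\cU$ and $A_2=\cO_\bO$ on $\cU$. Let
$\bK_{ij}$ be the derived category of $\widetilde G$-equivariant dg modules over
$A_i\otimes^{\mathbf L}_{\cO_\cU}A_j^{\mathrm{op}}$ with bounded coherent
cohomology. Both algebras locally have finite global dimension. So the derived
tensor products over them make $\bK$ a bicategory.

We have $\bK_{11}=\cC^\gr(\cU)$, and we view $\cS^c$ inside it by
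Lemma~\ref{lem:quot}. The heart of the standard t-structure on $\bK_{22}$ is
$\Rep(\widetilde Z)$. We regard $V\in\Rep(F)$ as an object of this heart, with
$U$ and $\Gm$ acting trivially. Let $\cB\subset\bK_{22}$ be the full subcategory
of finite sums of the objects $V(n)$. It is rigid monoidal.

\subsection{Pure objects on the orbit}
The Slodowy slice $S=e+\dg^f$ lies in $\cU$ and is stable under $F\times\Gm$. It
meets $\bO$ transversally, in the single point $e$. So derived restriction to
$S$ is a monoidal functor from $\bK_{22}$ to the $F\times\Gm$-equivariant
modules over $\Lambda=k\otimes^{\mathbf L}_{\cO(S)}k$. Koszul duality gives
\[
 \Ext^*_\Lambda(k,k)=\Sym(\fs[-2]).
\]
Let $V,V'\in\Rep(F)$. The map $\dG\times S\to\dg$ is smooth, so the local Ext
sheaves between $V$ and $V'$ can be computed on $S$. They vanish in odd degrees.
In degree $2j$ one gets the equivariant bundle on $\bO$ with fibre
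$V^*\otimes V'\otimes\Sym^j\fs$. The local-to-global spectral sequence is
therefore
\begin{equation}\label{eq:ss}
 E_2^{p,2j}=H^p\bigl(\fu,\,V^*\otimes V'\otimes\Sym^j\fs\bigr)^F
 \ \Longrightarrow\ \Ext^{p+2j}(V,V').
\end{equation}
It respects weights and composition. Its edge map to $E_2^{0,*}$ is restriction
to $S$. By \eqref{eq:weights},
\begin{equation}\label{eq:bound}
 E_2^{p,2j}\text{ has weights}\ge p+2j,\qquad\text{so}\qquad
 \Ext^n(V,V')\text{ has weights}\ge n .
\end{equation}

\begin{lem}\label{lem:criterion}
Let $K\in\bK_{22}$. If $H^i(K)$ has the single weight $i$ for every $i$, then
$K\in\cB$.
\end{lem}

\begin{proof}
The Lie algebra $\fu$ lowers weights, so it acts trivially on $H^i(K)$. Thus
$H^i(K)[-i]=V_i(-i)$ for some $V_i\in\Rep(F)$. The space
$\Hom(V_i(-i),V_j(-j)[1])$ is the part of weight $i-j$ of
$\Ext^{i-j+1}(V_i,V_j)$. It vanishes by \eqref{eq:bound}. By induction, the
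truncation triangles of $K$ split.
\end{proof}

\begin{prop}\label{prop:slice}
Restriction to $S$ defines a full, essentially surjective monoidal functor
$\cB\to\cV$ with nilpotent kernel.
\end{prop}

\begin{proof}
On the slice, $\Hom(V,V'(n))$ is zero for odd $n$. For even $n$ it is the part
of weight $n$ of $(V^*\otimes V'\otimes\Sym^{n/2}\fs)^F$. By \eqref{eq:weights},
this is
\begin{equation}\label{eq:homV}
 (V^*\otimes V'\otimes\Sym^{n/2}\ff)^F .
\end{equation}
On the graded endomorphisms of the unit, the monoidal product agrees with
composition, and both are the multiplication of $\Sym(\ff)$. These endomorphisms
have even degree, so no signs occur. Hence the objects $V(n)$ on the slice span
a monoidal category equivalent to $\cV$. This defines the functor and shows that
it is essentially surjective.

The space \eqref{eq:homV} lies in the lowest possible weight of
$V^*\otimes V'\otimes\Sym^{n/2}\fs$, so it is killed by $\fu$. It is therefore
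the part of weight $n$ of $E_2^{0,n}$. The differentials leaving it land in
total degree $n+1$ and weight $n$, so they vanish by \eqref{eq:bound}. This
proves fullness.

A morphism in the kernel has filtration degree $p\ge1$ in \eqref{eq:ss}.
Filtration degrees add under composition, and $E_2^{p,*}=0$ for $p>\dim\fu$. So
any composite of $\dim\fu+1$ such morphisms is zero.
\end{proof}

\subsection{An adjunction and a retraction}
Since $\epsilon A_e\epsilon=k$, the projective module $A_e\epsilon$ is
indecomposable. Its simple quotient $L_e$ is $\widetilde Z$-equivariant, because
$\epsilon$ and the radical are invariant. Let $L\in\bK_{12}$ be the
corresponding vector bundle on $\bO$, with its left action of $A$. Let
$L^*\in\bK_{21}$ be the dual bundle.

The action map $\one_1\to LL^*$ and the evaluation map $L^*L\to\one_2$ make
$L^*$ left adjoint to $L$. Indeed, the triangle identities concern endomorphisms
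of objects in the hearts, so they can be checked on $H^0$, where they are the
usual ones. The complex $L^*L$ lies in degrees $\le0$. Since $L_e$ is simple,
evaluation gives
\begin{equation}\label{eq:top}
 H^0(L^*L)=L_e^*\otimes_{A_e}L_e\xrightarrow{\ \sim\ }k .
\end{equation}

Define $\Theta:\bK_{22}\to\bK_{11}$ by $\Theta(K)=LKL^*$. It is exact for the
standard t-structures, because $L$ is locally free over $\cO_\bO$. For
irreducible $V\in\Rep(F)$, the equivariant bimodules
$\Theta(V)=L_e\otimes V\otimes L_e^*$ are simple. They are pairwise
non-isomorphic, even as ungraded objects. By Theorem~\ref{thm:bez}(3) there are
distinct elements $w(V)\in c$ and integers $m(V)$ with
\begin{equation}\label{eq:theta}
 \Theta(V)\cong B_{w(V)}[a]\langle m(V)\rangle .
\end{equation}
Put $d=w(k)$, where $k$ is the trivial representation.

\begin{lem}\label{lem:norm}
For every irreducible $V$ we have $m(V)=a$, that is,
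$\Theta(V)\cong B_{w(V)}(a)$.
\end{lem}

\begin{proof}
For $E\in\Rep(\dG)$, let $p_{E,V}(t)$ be the trace of $h(t)$ on $\Hom_F(V,E)$.
This space is a representation of $\SL_2$, so $p_{E,V}(t)=p_{E,V}(t^{-1})$. We
have $E\otimes\Theta(k)\cong\Theta(E|_{\widetilde Z})$. Comparing graded
composition factors gives, modulo the span of the $b_w$ supported on $\partial$,
\begin{equation}\label{eq:centre}
 z_E\,b_d\equiv\sum_V(-v)^{m(V)-m(k)}\,p_{E,V}(-v)\,b_{w(V)} .
\end{equation}
The left side is bar-invariant by Proposition~\ref{prop:lift}(3). So each
coefficient is invariant under $v\mapsto v^{-1}$. Every $V$ occurs in some $E$,
and then $p_{E,V}\ne0$. It follows that $m(V)=m(k)=:m$.

Next, $\Theta(k)\Theta(k)=\Theta(L^*L)$. By \eqref{eq:top}, its cohomology in
degree zero is $B_d[a]\langle m\rangle$. On the other hand $B_dB_d$ is, on
$\cU$, a sum of objects $B_w(n)$ with $w\in c$. So $\Theta(k)\Theta(k)$ is a sum
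of objects $B_w[n+2a]\langle n+2m\rangle$. Those in degree zero have $n=-a$ and
twist $2m-a$. Hence $2m-a=m$.
\end{proof}

\begin{lem}\label{lem:closed}
We have $L\,\cB\,L^*\subset\cS^c$ and $L^*\cS^cL\subset\cB$. The counit
$L^*L\to\one_2$ is a split epimorphism.
\end{lem}

\begin{proof}
The first inclusion is Lemma~\ref{lem:norm}. Let $T\in\cS^c$ and $K=L^*TL$. Then
$\Theta(K)\cong B_dTB_d(2a)$ is a sum of objects $B_w(n)$ with $w\in c$. Thus
$\Theta(H^i(K))=H^i(\Theta(K))$ is a sum of simple objects
$B_w(a)\langle-i\rangle$. A composition factor $V\langle r\rangle$ of $H^i(K)$
contributes the factor $B_{w(V)}(a)\langle r\rangle$, so $r=-i$. This means that
$H^i(K)$ has weight $i$, and $K\in\cB$ by Lemma~\ref{lem:criterion}.

In particular $L^*L\in\cB$ is the sum of its shifted cohomology objects. By
\eqref{eq:top}, the counit restricts to an isomorphism on the summand in degree
zero.
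\end{proof}

\subsection{Proof of Theorem~\ref{thm:cell}}
Put $\bS_{11}=\cS^c$ and $\bS_{22}=\cB$. Let $\bS_{12}\subset\bK_{12}$ and
$\bS_{21}\subset\bK_{21}$ be the full subcategories of finite sums of the
objects $TLK$ and $KL^*T$ respectively, where $T\in\cS^c$ and $K\in\cB$. By
Lemma~\ref{lem:closed}, these four categories are closed under composition. Part
(1) follows from the adjunction $L^*\dashv L$ and the rigidity of $\cS^c$ and
$\cB$. Part (2) follows from Lemmas~\ref{lem:norm} and~\ref{lem:closed}. Part
(3) is Proposition~\ref{prop:slice}. \qed

\section{Simple birepresentations of equivariant free modules}\label{sec:V}

Put $H=F\times\Gm$. Identify $\operatorname{Spec}R=\ff^*$ with $\ff$ by an
invariant form on $\dg$. Then $(g,t)\in H$ acts on $\ff$ by $t^{-2}\Ad_g$. For a
finite-dimensional $H$-submodule $E\subset R$, let $\mu_E:E\otimes R\to R$ be
multiplication. It is a morphism in $\cV$.

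\subsection{The nilpotent orbit of a simple birepresentation}

\begin{lem}\label{lem:orbit}
Let $\cN$ be a simple birepresentation of $\cV$. There is a unique nilpotent
$F$-orbit $\bO'\subset\ff$ such that $\mu_E$ acts by zero if $E$ vanishes on
$\bO'$, and by split epimorphisms otherwise. The annihilator of $\cN$ consists
of the morphisms that vanish on $\bO'$.
\end{lem}

\begin{proof}
Fix $E$, and consider the morphisms $N'\to N$ of $\cN$ that factor through
$(\mu_E)_N$. By naturality they form an ideal, and it is stable because $\cV$ is
symmetric. Since $\cN$ is simple, either $\mu_E$ acts by zero or every
$(\mu_E)_N$ is a split epimorphism.

Let $\fp\subset R$ be the sum of the submodules $E$ of the first kind. The
morphism $\mu_E\otimes\mu_{E'}$ is a split epimorphism followed by $\mu_{EE'}$.
Hence $\fp$ is a proper $H$-stable ideal, and
\[
 EE'\subset\fp\quad\Longrightarrow\quad E\subset\fp\ \text{ or }\ E'\subset\fp .
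\]
Applying this to finite-dimensional generating submodules of $H$-stable ideals,
we see that $\fp$ is radical. We also see that its zero set is not a union of
two smaller closed $H$-stable subsets.

Let $z\in R^F$ be homogeneous of degree $n>0$, and let $N\neq0$. If
$z\notin\fp$, then $z^j:N(-jn)\to N$ is a split epimorphism for every $j$. So
$\Hom(N,N(-jn))\ne0$ for all $j$, contrary to the definition of a
birepresentation. Thus the zero set of $\fp$ lies in the nilpotent cone of
$\ff$. That cone has finitely many $F$-orbits, each of them $H$-stable. So the
zero set is the closure of one orbit $\bO'$.

Finally, a morphism of $\cV$ acts by zero if and only if its mate
$E_0\otimes R\to R$ does. The mate is a split epimorphism followed by $\mu_E$,
where $E$ is the image of $E_0$. This gives the last assertion.
\end{proof}

\subsection{Restriction to the stabilizer}
Let $x\in\ff$ be nilpotent, with orbit $\bO'$ and stabilizer $H_x\subset H$.
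Taking the fibre at $x$ is a monoidal functor $\cV\to\Rep(H_x)$.

\begin{prop}\label{prop:local}
Restriction along this functor is a bijection from the equivalence classes of
simple split birepresentations of $\Rep(H_x)$ to the equivalence classes of
simple birepresentations of $\cV$ with orbit $\bO'$.
\end{prop}

\begin{proof}
Let $\widehat\cN$ be the abelian category of linear presheaves on a module
$\cN$. Its compact projective objects are the objects of $\cN$. Since $H$ is
reductive, the presheaves on $\cV$ form the category $\QCoh^H(\ff)$. So an
action of $\cV$ on $\cN$ extends uniquely to an action of $\QCoh^H(\ff)$ on
$\widehat\cN$ that preserves colimits in each variable. Consider the monoidal
functor
\[
 j^*:\QCoh^H(\ff)\longrightarrow\QCoh^H(\bO')=\operatorname{Ind}\Rep(H_x).
\]
It is a localization, as its right adjoint $j_*$ is fully faithful.

\emph{Step 1: descent.} Let $\cN$ be a simple birepresentation of $\cV$ with
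orbit $\bO'$. We show that the unit $M\to j_*j^*M$ acts by isomorphisms, for
every $M$. Let $\fp$ and $J$ be the ideals of $\overline{\bO'}$ and of
$\overline{\bO'}\setminus\bO'$. Every $K\in\widehat\cN$ is a quotient of a sum
of objects of $\cN$. So Lemma~\ref{lem:orbit} shows that
\begin{equation}\label{eq:onto}
 \fp K\to K\ \text{is zero},\qquad J^nK\to K\ \text{is surjective for all }n .
\end{equation}
Here $\fp K$ and $J^nK$ denote the actions of the modules $\fp$ and $J^n$ on
$K$. By the first statement, $M\to M/\fp M$ acts by isomorphisms. By the second,
a module killed by $J^n$ acts by zero. Hence every $J$-torsion module acts by
zero.

The kernel and cokernel of $M/\fp M\to j_*j^*M$ are $J$-torsion. By right
exactness, it remains to show that an inclusion $M\subset M'$ with $J$-torsion
cokernel acts by monomorphisms. Filtered colimits are exact in $\widehat\cN$, so
we may assume $J^nM'\subset M$. Let $K_0$ be the kernel of $MK\to M'K$. The
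multiplication $J^n\otimes_RM\to M$ factors through $J^n\otimes_RM'$. Hence the
composite $J^nK_0\to K_0\subset MK$ is zero. By \eqref{eq:onto}, $K_0=0$.

The action therefore descends uniquely to a colimit-preserving action of
$\operatorname{Ind}\Rep(H_x)$.

\emph{Step 2: the descended action is split.} The action of $V\in\Rep(H_x)$ has
a colimit-preserving right adjoint, the action of $V^*$. So it preserves $\cN$.
Let $0\to V'\to V\to V''\to0$ be exact and let $N\in\cN$. Then
$V'N\to VN\to V''N\to0$ is exact. For $N'\in\cN$, the map $V^*N'\to V'^*N'$ is
surjective, so $\Hom(N',V'N)\to\Hom(N',VN)$ is injective by adjunction. Thus
$0\to V'N\to VN\to V''N\to0$ is exact. It splits because $V''N$ is projective.

\emph{Step 3: uniqueness.} A split action of $\Rep(H_x)$ on $\cN$ is exact in
the first variable. So it extends to a colimit-preserving action of
$\operatorname{Ind}\Rep(H_x)$ on $\widehat\cN$. Its pullback along $j^*$ is the
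extension of the restricted $\cV$-action. Since $j^*$ is a localization, the
split action is determined by its restriction. For the same reason, a
$\cV$-linear equivalence between split modules is $\Rep(H_x)$-linear.

\emph{Step 4: ideals.} Let $\cN$ be split and let $V\in\Rep(H_x)$. Since
$V=j^*j_*V$, there is a surjection $p:E\to V$ with $E\in\Rep(H)$. For a morphism
$g:N\to N'$, choose a section $\sigma$ of $p_N$. Then
$Vg=p_{N'}\circ Eg\circ\sigma$. So the $\cV$-stable ideals and the
$\Rep(H_x)$-stable ideals coincide, and the two notions of simplicity agree.
Lastly, the fibre of $\mu_E$ at $x$ is zero if $E$ vanishes on $\bO'$ and is
surjective otherwise. So the restriction of a simple split birepresentation has
orbit $\bO'$.
\end{proof}

\begin{example}\label{ex:basic}
Let $h'$ be the cocharacter of a homomorphism $\SL_2\to F$ with nilpotent
element $x$. Then $t\mapsto(h'(t),t)$ embeds $\Gm$ in $H_x$. By restriction,
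$\Rep(H_x)$ acts on the category $\Rep(\Gm)$ of graded vector spaces. This
category is semisimple and has one indecomposable object up to shift. So it is a
finitary simple split birepresentation.
\end{example}

\section{Proof of the Main Theorem}\label{sec:proof}

We first sort the simple birepresentations by their apex.

\begin{lem}\label{lem:apex}
Let $\cM$ be a simple birepresentation of $\cS_\hbar$. There is a unique cell
$c$ such that the action factors through $\cS^c$ and the objects $B_w$,
$w\in c$, act nontrivially.
\end{lem}

\begin{proof}
Since $\hbar$ is central, the morphisms that factor through the maps
$\hbar:X(-2)\to X$ form an ideal of $\cM$. If it were the unit ideal, we would
have $\Hom(X,X(-2j))\ne0$ for all $j\geq0$ and all $X\neq0$. So $\hbar$ acts by
zero, and $\cM$ is a birepresentation of $\cS$.

Suppose that $\cS_Y$ acts nontrivially. The morphisms that factor through
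objects $TX$, with $T\in\cS_Y$, form a nonzero ideal. Hence every object of
$\cM$ is a summand of such an object. If $\cS_{Y'}$ also acts nontrivially, it
follows that $\cS_Y\cS_{Y'}\subset\cS_{Y\cap Y'}$ does too. So there is a
smallest $Y$ for which $\cS_Y$ acts nontrivially. It is the support of some
$B_w$, and thus the closure of an orbit. The cell of this orbit is the only one
that can have the stated properties. It has them, because any two objects of a
two-sided cell generate the same two-sided ideal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a cell $c$, and let $\bS$, $L$ and $d$ be as in Theorem~\ref{thm:cell}.

\emph{The bijection.} The unit $\one_2$ is a summand of $L^*L$. So every
$\bS$-module is generated by its first component. By Lemma~\ref{lem:morita} with
$i=1$, each $\cS^c$-module $\cM_1$ extends to an $\bS$-module $(\cM_1,\cM_2)$,
uniquely up to equivalence, and one is simple if and only if the other is. We
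have $\cM_2\ne0$ exactly when $LL^*\cong B_d(a)$ acts nontrivially. A simple
$\bS$-module with $\cM_2\neq0$ is generated by $\cM_2$. Lemma~\ref{lem:morita}
with $i=2$ now gives a bijection $\cM_1\mapsto\cM_2$ from the simple
$\cS^c$-modules on which $B_d$ acts nontrivially to the simple $\cB$-modules.

Every object of $\cM_1$ is a summand of some $PN$, with $P\in\bS_{12}$. Every
object of $\cM_2$ is a summand of some $L^*X$. Moreover,
\begin{equation}\label{eq:homs}
 \Hom(X,PN(n))\cong\Hom(P^\vee X,N(n)),\qquad
 \Hom(L^*X,N(n))\cong\Hom(X,LN(n)).
\end{equation}
So $\cM_1$ is a birepresentation if and only if $\cM_2$ is.

By Theorem~\ref{thm:cell}(3) and Lemma~\ref{lem:nil}, the simple
birepresentations of $\cB$ are those of $\cV$. By Lemma~\ref{lem:orbit} and
Proposition~\ref{prop:local}, these correspond to pairs formed by a nilpotent
orbit $\Ad_Fx\subset\ff$ and a simple split birepresentation $\cN$ of
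$\Rep(H_x)$. The underlying category of $\cN$ is $\cM_2$.

Now let $c$ vary, using Lemma~\ref{lem:apex}. By the Jacobson--Morozov and
Kostant theorems, applied first to $\dG$ and then to $F$, the pairs formed by a
nilpotent orbit of $\dG$ and a nilpotent $F$-orbit in $\ff$ correspond to the
elements $\psi\in\Psi$. Under this correspondence $H_x=H_\psi$. This proves the
bijection and part (1).

\emph{Finiteness.} By \eqref{eq:homs}, the graded Hom spaces of $\cM_1$ are
finite-dimensional if and only if those of $\cM_2$ are. Assume that they are, so
that both categories are Krull--Schmidt. If $\cM_1$ has finitely many
indecomposable objects up to shift, then so does $\cM_2$, whose objects are
summands of the $L^*X$.

For the converse, recall that $c$ is a finite union of right cells \cite{Lu87}.
Choose elements $w_1,\dots,w_r$, one in each. Choose $T_i,T_i'\in\cS^c$ such
that $B_{w_i}$ is a summand of $T_iLL^*T_i'$. Every $B_w$ with $w\in c$ is a
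summand of some $B_{w_i}T$. By the proof of Lemma~\ref{lem:apex}, every
indecomposable object of $\cM_1$ is a summand of some $B_wX$ with $w\in c$. It
is therefore a summand of $T_iLN$, for some $i$ and some indecomposable
$N\in\cM_2$. If $\cM_2$ is finitary, this leaves finitely many possibilities up
to shift. Together with Example~\ref{ex:basic}, this proves part (2).

\emph{Annihilators.} Let $\cJ_\psi\subset\cB$ be the ideal of morphisms whose
image in $\cV$ vanishes on $\Ad_Fx$. By Lemma~\ref{lem:orbit}, it is the
annihilator of $\cM_2$. We make two claims.
\begin{enumerate}
\item[(a)] A morphism $g$ of $\cS^c$ annihilates $\cM_1$ if and only if
$QgP\in\cJ_\psi$ for all $P\in\bS_{12}$ and $Q\in\bS_{21}$.
\item[(b)] A morphism $g$ of $\cB$ lies in $\cJ_\psi$ if and only if $LgL^*$
annihilates $\cM_1$.
\end{enumerate}
The forward implications are clear. For the converse in (a), the morphism
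$g_{PN}$ is killed by every $Q$. So it lies in an ideal whose second component
is zero, and it vanishes by Lemma~\ref{lem:morita}(2). Every object of $\cM_1$
is a summand of some $PN$, so $g$ acts by zero. For the converse in (b), the
morphism $L^*LgL^*L$ annihilates $\cM_2$, and $g$ is a retract of it.

By (a), the annihilator $\cI_\psi$ depends only on $\psi$. It determines the
apex, and hence the orbit of $e$. For a fixed apex, (a) and (b) show that
$\cI_\psi\subseteq\cI_{\psi'}$ if and only if $\cJ_\psi\subseteq\cJ_{\psi'}$.
The functor $\cB\to\cV$ is full, so we may test this on the morphisms $\mu_E$.
The inclusion therefore holds if and only if $x'\in\overline{\Ad_Fx}$. In
particular $\cI_\psi$ determines $\psi$. Every $\psi$ occurs by
Example~\ref{ex:basic}, and part (3) follows.
\end{proof}

\section{Central characters, a case study of the basic finitary examples}
\label{sec:case}

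Let $\cM_\psi=\cM(\psi,\Rep(\Gm))$ be the finitary simple birepresentation given
by Example~\ref{ex:basic}. Let $h$ and $h'$ be the cocharacters of the two
factors of $\psi$. The infinitesimal character of an Arthur parameter is
obtained by restricting it to the diagonal torus of $\SL_2\times\SL_2$. Up to a
sign, the same rule appears in the split Grothendieck group of $\cM_\psi$.

\begin{prop}
For $E\in\Rep(\dG)$, the central element $z_E$ acts on the nonzero submodule
$\bH\,b_d\,K_0(\cM_\psi)$ by the scalar $\tr\bigl(h(-v)h'(v),E\bigr)$.
\end{prop}

\begin{proof}
The submodule is nonzero because $B_d$ acts nontrivially. Let $X\in\cM_\psi$ and
let $V\in\Rep(F)$ be irreducible. The object $V$ acts on $\Rep(\Gm)$ as a sum of
shifts, with graded multiplicity $\tr(h'(v),V)$. Applying $L$ to $VL^*X$ and
using Lemma~\ref{lem:norm}, we obtain
\[
 b_{w(V)}[X]=\tr(h'(v),V)\,b_d[X].
\]
The objects of $\cS_\partial$ act by zero. So \eqref{eq:centre} gives
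\[
 z_E\,b_d[X]=\sum_Vp_{E,V}(-v)\tr(h'(v),V)\,b_d[X]
 =\tr\bigl(h(-v)h'(v),E\bigr)\,b_d[X].
\]
The assertion follows because $z_E$ is central.
\end{proof}

\begin{example}
For $G=\SL_2$, the group $W$ is infinite dihedral and $\dG=\mathrm{PGL}_2$. There
are two cells and three parameters:
\[
\begin{array}{c|c|c|c}
 e & x & \text{apex} & H_\psi\\ \hline
 \text{regular} & 0 & \{1\} & \Gm\\
 0 & 0 & W\setminus\{1\} & \mathrm{PGL}_2\times\Gm\\
 0 & \text{regular} & W\setminus\{1\} & \mathbb G_a\rtimes\Gm
\end{array}
\]
The last two rows give finitary simple birepresentations with the same apex. The
annihilator for the third row is strictly contained in the annihilator for the
second.
\end{example}

\end{document}
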